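# The cohomology rings of spaces of genus zero stable maps to G/P

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the rational cohomology ring of $\overline M_{0,n}(G/P,\beta)$ for every projective homogeneous variety $G/P$ and all $n$ and $\beta$. The ring is spanned by tautological classes, as conjectured by Oprea. For all flag varieties of $SL_m$ and $Sp_{2m}$, the relations are WDVV and the vanishing of Chern classes of vector bundles above their rank. In every Lie type, the same relations present the equivariant ring modulo torsion, and a finite recursion produces all relations. WDVV alone suffices for projective spaces but not for Grassmannians.

## 1. Introduction

### 1.1. Previous results

Behrend and O'Halloran [BO] set out to compute the cohomology rings of the spaces of genus zero stable maps, and treated $\overline M_{0,0}(\mathbb P^r,d)$ for $d\le3$. The best results known to me are the following.

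- Degree zero is due to Keel [Ke] and Kontsevich–Manin [KM]. Bae and Schmitt [BS] extended this to stacks of prestable curves.
- For $\mathbb P^r$, Getzler and Pandharipande [GeP] found the Betti numbers. Mustață and Mustață [MM] presented the ring for all $n$ and $d$.
- Oprea [O1] proved that the cohomology is tautological for flag varieties of $SL_m$. He conjectured this for all $G/P$ and proved it in codimension one [O2].
- Oprea [O2] also found the relations in codimension one for $SL_m$ flag varieties, and bases in codimension two for Grassmannians. He suggested that all relations might follow from the topological recursion relations. Bae [Ba] asked which relations come from moduli of curves.

I know of no earlier presentation in all degrees for any Grassmannian other than projective space.

### 1.2. Decorated trees

Let $G$ be a simply connected semisimple complex group. Let $T\subset B\subset P$ be a maximal torus, a Borel subgroup and a parabolic subgroup, and let $L\supset T$ be the Levi subgroup of $P$. The roots of $B$ are the negative ones. Put
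$$X=G/P,\qquad \Lambda=H^*_G(X)=\mathbb Q[\mathfrak t]^{W_L},\qquad \Lambda_G=\mathbb Q[\mathfrak t]^W .$$
Then $H^*(X)=\Lambda/\Lambda_G^+\Lambda$. Coefficients are rational, and the degree of a class is its complex codimension. Write $\overline M=\overline M_{0,N}(X,\beta)$, where $N$ is a finite set, $\beta$ is effective, and $|N|\ge3$ if $\beta=0$.

A *stable tree* $\Gamma$ has legs labelled by $N$, and its vertices carry effective classes $\beta_v$ with sum $\beta$. Let $N_v$ be the set of flags (legs and half-edges) at $v$. We require $|N_v|\ge3$ if $\beta_v=0$.

Let $D_\Gamma$ be the commutative algebra generated by symbols $e_h(a)$ and $\kappa_v(a)$, for flags $h$, vertices $v$ and $a\in\Lambda$. Their degrees are $\deg a$ and $\deg a-1$. We impose the following rules.

- Each $e_h$ is an algebra homomorphism, and $e_h=e_{h'}$ if $h,h'$ form an edge.
- Each $\kappa_v$ is linear, $\kappa_v(1)=0$, and $\kappa_v(a)=a\cdot\beta_v$ if $\deg a=1$.
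- If $\beta_v=0$, then $\kappa_v=0$ and the $e_h$ with $h\in N_v$ coincide.

A *decorated tree* is a symbol $[\Gamma,c]$, linear in $c\in D_\Gamma$ and taken up to isomorphism. It stands for the pushforward of $c$ under the gluing map. Here $e_h(a)$ is an evaluation class, and $\kappa_v(a)$ is the integral of $a$ over the part $v$ of the universal curve.

A *splitting* of $v$ distributes $N_v$ and $\beta_v$ over an ordered pair of adjacent vertices $v',v''$, so that the new tree $\Gamma'$ is stable. The substitution $\kappa_v=\kappa_{v'}+\kappa_{v''}$ maps $D_\Gamma$ to $D_{\Gamma'}$.

Choose four *insertions* $s_1,\dots,s_4$ at $v$. Each is a flag at $v$ (without repetition) or, if $\beta_v\neq0$, an element of $\Lambda$. Define symmetric brackets by
$$\langle h\rangle_v=1,\quad \langle a\rangle_v=\kappa_v(a),\quad \langle h,h'\rangle_v=0,\quad \langle h,a\rangle_v=e_h(a),\quad \langle a,b\rangle_v=\kappa_v(ab).$$
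For $c\in D_\Gamma$ put
$$\begin{aligned}(s_1s_2|s_3s_4)={}&\big[\Gamma,\ c\,\big(\langle s_1,s_2\rangle_v\langle s_3\rangle_v\langle s_4\rangle_v+\langle s_1\rangle_v\langle s_2\rangle_v\langle s_3,s_4\rangle_v\big)\big]\\&+\sum_{\Gamma'}\big[\Gamma',\ c\,\langle s_1\rangle_{v'}\langle s_2\rangle_{v'}\langle s_3\rangle_{v''}\langle s_4\rangle_{v''}\big].\end{aligned}\tag{1}$$
The sum is over splittings that send any flags among $s_1,s_2$ to $v'$ and any flags among $s_3,s_4$ to $v''$. The *WDVV relations* are
$$(s_1s_2|s_3s_4)=(s_1s_3|s_2s_4).$$
Let $\mathcal W=\mathcal W_{N,\beta}$ be the span of the decorated trees modulo WDVV. It is finite-dimensional in each degree. Define $\mathcal W(X)$ in the same way, with $H^*(X)$ in place of $\Lambda$.

### 1.3. Results

**Theorem A (Oprea's conjecture).** *The space $\mathcal W$ is a graded ring under the explicit product of §3.3. The natural maps*
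$$\mathcal W\to H_G^*(\overline M),\qquad \mathcal W(X)\to H^*(\overline M)$$
*are surjective ring homomorphisms. Both targets coincide with the corresponding Chow rings.*

Let $I=I_{N,\beta}$ be the kernel of the first map. The kernel of the second is the image of $I$ (§3.3). Moreover $I_{\emptyset,\beta}=\pi_*I_{\{1\},\beta}$, where $\pi$ forgets the marking (§4). So it remains to find $I$ when $N\neq\emptyset$.

Let $E$ be a $P$-module that is a quotient of a $G$-module, so that it defines a globally generated bundle on $X$. For $h\in N$, consider
$$K_h(E)=R\pi_*\big(E(-x_h)\big),$$
where $\pi$ is the universal curve and $x_h$ is the marked section. Grothendieck–Riemann–Roch expresses its Chern classes as elements of $\mathcal W$.

Over $\overline M$, the bundle $E(-x_h)$ is a quotient of a sum of copies of $\mathcal O(-x_h)$, so it has no $H^1$. Hence $K_h(E)$ is a vector bundle there, of rank $c_1(E)\cdot\beta$. This gives the *Chern relations*
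$$c_k\big(K_h(E)\big)\in I\qquad\text{for }k>c_1(E)\cdot\beta.\tag{2}$$
A relation can be *glued* into a vertex of any decorated tree to give another relation. Let $J_{N,\beta}\subset I_{N,\beta}$, for $N\ne\emptyset$, be the smallest family of ideals that contains (2) and is closed under gluing.

**Theorem B.** *Let $G=SL(V)$ or $Sp(V)$, and let $P$ be any parabolic subgroup. Then $I=J$. It suffices to use (2) for the duals of the $P$-submodules $V_1\subset\dots\subset V_\ell=V$.*

This presents the ring for all ordinary and symplectic Grassmannians and flag varieties, in all degrees.

**Theorem C.** *For every $G/P$ and any $h\in N$,*
$$I=\{r\in\mathcal W:\ e_h(a)\,r\in J\ \text{ for some }0\neq a\in\Lambda_G\}.$$
*That is, $H^*_G(\overline M)$ is $\mathcal W/J$ modulo $\Lambda_G$-torsion.*

The next theorem finds $I$ in every type by finite linear algebra in each degree, without saturation. Let $I^\partial\subset I$ be spanned by relations glued into trees with at least one edge. These come from pairs $(N_v,\beta_v)$ with $\beta_v<\beta$, or with $\beta_v=\beta$ and $|N_v|<|N|$. So $I^\partial$ is known by induction.

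We indicate the parabolic by a superscript. Suppose that an effective class $\beta$ on $G/B$ has image $\bar\beta\ne0$ on $G/P$. Put
$$q_\beta^*:\mathcal W^P_{N,\bar\beta}\to\mathcal W^B_{N,\beta}/I^\partial,\qquad[\Gamma,c]\mapsto\sum[\tilde\Gamma,c].\tag{3}$$
The sum is over all lifts of the vertex degrees to effective classes with sum $\beta$. We show in §7 that this is well defined.

**Theorem D.** *Let $N\neq\emptyset$. For every $P$ we have $I_{N,0}=0$, and the other ideals are determined as follows.*

1. *Let $\beta\ne0$ be effective on $G/B$. Choose a simple root $\alpha$ with $m=\alpha\cdot\beta>0$, and put $\beta'=\beta-\lceil m/2\rceil\alpha^\vee$. Then $\beta'$ is effective. Let $P_\alpha$ be the minimal parabolic attached to $\alpha$.*
   - *If $\beta'\neq0$, the ideal $I^B_{N,\beta}/I^\partial$ is generated by the $q_\beta^*r$, where $r\in\mathcal W^{P_\alpha}_{N,\bar\beta}$ satisfies $q_{\beta'}^*r\in I^B_{N,\beta'}/I^\partial$.*
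   - *If $\beta'=0$, it is generated by (2) for the two-dimensional $P_\alpha$-module $E_\alpha$ of highest weight $\omega_\alpha$.*
2. *For any $P$ and any effective $\bar\beta\neq0$, choose an effective lift $\beta$ with $\gamma\cdot\beta\ge-1$ for all positive roots $\gamma$ of $L$. Then $I^P_{N,\bar\beta}$ is the preimage of $I^B_{N,\beta}/I^\partial$ under $q_\beta^*$.*

**Corollary E.** *For $X=\mathbb P^r$ we have $H^*(\overline M)=\mathcal W(X)$. For $X=Gr(2,m)$, three markings and degree $d$ with $1\le d\le m-4$, the map $\mathcal W(X)\to H^*(\overline M)$ has a kernel in codimension $d+1$.*

Behrend and O'Halloran close their paper by remarking that they know no simple motivation for their relations. By Corollary E, all relations for $\mathbb P^r$ come from $H^{r+1}=0$ and WDVV. On the other hand, every relation pulled back from moduli of prestable curves already holds in $\mathcal W$, by Theorem 4 below. So Oprea's suggestion fails for Grassmannians.

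Outside types A and C, I do not claim that $I=J$. There the answer is given by Theorems C and D.

### 1.4. Method

A map to $G/P$ is a $P$-bundle together with a trivialization of the induced $G$-bundle. This viewpoint is standard in the theory of Eisenstein series [BG]. It embeds $[\overline M/G]$ as an open substack of a smooth stack of $P$-bundles on nodal curves. We prove that this stack has Chow ring $\mathcal W$, and then find the cycles on the complement.

The generators come from Atiyah–Bott [AB]. The relations (2) are analogous to Mumford's relations on moduli of bundles [Ki]. The weight argument in §3.2 follows Petersen [Pe] and Bae–Schmitt [BS].

## 2. Stable $P$-bundles

### 2.1. The stack

Let $\mathfrak B=\mathfrak B_{N,\beta}$ classify $N$-pointed prestable genus zero curves $C$ with a $P$-bundle of degree $\beta\in\pi_1(P)=H_2(X,\mathbb Z)$, subject to two conditions:

- the degree on each component is effective;
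- each component of degree zero has at least three special points, and the bundle is trivial on it.

Trivial bundles on genus zero curves are rigid, so these conditions are open. Bundles on curves are unobstructed, so $\mathfrak B$ is smooth over the stack of prestable curves. A superscript $\circ$ denotes the locus of smooth curves.

Each $a\in\Lambda=A^*(BP)$ gives a characteristic class on the universal curve. Put $e_h(a)=x_h^*a$ and $\kappa(a)=\pi_*a$. The complex $K_h(E)$ is defined on all of $\mathfrak B$.

A bundle that is trivial on a rational subtree descends when the subtree is contracted. Hence the usual constructions for stable maps [FP] apply.

- We have $\mathfrak B_{N,0}=\overline M_{0,N}\times BP$.
- The forgetful map $\mathfrak B_{N\sqcup\{\bullet\},\beta}\to\mathfrak B_{N,\beta}$ is the universal curve. Its pullback preserves $e_h(a)$ and $\kappa(a)$.
- Let $\mathfrak B_\Gamma$ be the fibre product of the $\mathfrak B_{N_v,\beta_v}$ over one copy of $BP$ for each edge. The projections $p_v$ are smooth, and the gluing map $\xi_\Gamma:\mathfrak B_\Gamma\to\mathfrak B$ is finite and representable.
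- The locus $\mathfrak B^\circ_\Gamma$ where all the pieces are smooth is an $\operatorname{Aut}\Gamma$-torsor over the stratum with dual tree $\Gamma$.

Let $\mathcal U\subset\mathfrak B$ be the open locus where the induced $G$-bundle is trivial on $C$. Over $\mathcal U$ this $G$-bundle is pulled back from the base. A reduction of the trivial $G$-bundle to $P$ is a map to $X$, and the stability conditions agree. Therefore
$$\mathcal U=[\overline M/G].$$

### 2.2. Conventions

Quasi-compact open substacks of $\mathfrak B$ are quotients of varieties by general linear groups. To see this, embed $C$ by a power of $\omega_C(\sum x_h)\otimes\mathcal L^3$, where $\mathcal L$ comes from an ample character of $P$. Then parametrize the bundle using a faithful representation and a Quot scheme.

We define Chow groups, Borel–Moore homology and mixed Hodge structures by the finite-dimensional approximations of [EG]. The Chow ring of a smooth quotient stack is its operational Chow ring, so it is contravariant for all morphisms. For a torsor under a connected linear group, the rational Chow ring of the total space is that of the base modulo the characteristic classes of positive degree [Br].

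Stratify $\mathfrak B$ by the dual tree and by the splitting types of the induced $L$-bundle on the components. The strata are quasi-compact. A splitting type has codimension $h^1$ of its adjoint bundle, so only finitely many strata have codimension below a given bound. Each computation in a fixed codimension therefore takes place on a large quasi-compact open substack. Spanning statements are understood on every such substack.

Our spanning arguments also work over the algebraic closure of any finitely generated extension of $\mathbb C$. Such a field is isomorphic to $\mathbb C$, and all the data are defined over $\mathbb Q$.

### 2.3. Two lemmas

**Lemma 1.** *Let $f:\mathcal Y\to\mathcal S$ be a smooth morphism of smooth quotient stacks. Suppose that a graded subring $R\subset A^*(\mathcal Y)$ surjects onto the Chow ring of every geometric fibre. Then for every locally closed $S\subset\mathcal S$, the group $A_*(f^{-1}S)$ is spanned by $R\cap f^*A_*(S)$.*

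*Proof.* Replace $\mathcal S$ by an approximating variety. By excision and Noetherian induction, we may assume that $S$ is integral and work over its generic point. The rational Chow group of the generic fibre injects into that of the geometric generic fibre. So it too is spanned by $R$. ∎

**Lemma 2.** *Let $Q$ be a parabolic subgroup of a connected reductive group, and write $A^*(BQ)=\mathbb Q[a_1,\dots,a_r]$ with $a_j$ homogeneous. Let $\mathrm{Bun}_Q$ be a connected component of the stack of $Q$-bundles on $\mathbb P^1$. Let $\Omega\to\mathrm{Bun}_Q$ be the torsor of trivializations at $\infty$.*

*Then $A^*(\mathrm{Bun}_Q)=H^*(\mathrm{Bun}_Q)$ is the polynomial ring on all $e_\infty(a_j)$ and those $\kappa(a_j)$ with $\deg a_j\ge2$. Also $A^*(\Omega)=H^*(\Omega)$ is the polynomial ring on these $\kappa(a_j)$.*

*Proof.* Choose a central cocharacter $\lambda$ of the Levi subgroup with positive weights on the nilradical. Conjugation by $\lambda(t)$ extends to a family of endomorphisms $\phi_t$ of $Q$ for $t\in\mathbb A^1$, and $\phi_0$ is the projection to the Levi subgroup. By homotopy invariance we may assume that $Q$ is reductive.

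The description of $H^*(\mathrm{Bun}_Q)$ is then the genus zero case of the Atiyah–Bott theorem [AB, HS]. By Grothendieck's splitting theorem, $\mathrm{Bun}_Q$ is stratified by classifying stacks of connected linear groups. These have no odd cohomology, and their cycle maps are bijective. By excision, the cycle map of $\mathrm{Bun}_Q$ is bijective.

For $\Omega$, use the torsor formula in Chow and the Eilenberg–Moore spectral sequence in cohomology. The latter degenerates because $H^*(\mathrm{Bun}_Q)$ is free over $H^*(BQ)$. ∎

## 3. The Chow ring of $\mathfrak B$

Send $[\Gamma,c]$ to $\xi_{\Gamma*}c\in A^*(\mathfrak B)$. We first check that a WDVV relation based at $\Gamma$ holds already on $\mathfrak B_\Gamma$.

Add a marking at $v$ for each insertion that is a class. Pull back the linear equivalence of two boundary points of $\overline M_{0,4}$, multiply by the evaluation classes, and forget the added markings. A splitting that stays stable contributes its term in the second line of (1).

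Otherwise a vertex of degree zero is contracted. If it has more than three special points, the pushforward vanishes for dimension reasons. If it has exactly three, it carries only $s_1,s_2$ or only $s_3,s_4$, and we get the first line of (1). So we have a map $\mathcal W\to A^*(\mathfrak B)$.

When $\beta\neq0$, let $H\in\Lambda$ denote a class of degree one with $H\cdot\beta=1$. Use the same convention at each vertex. Pandharipande's formula [Pa] for the cotangent class holds on $\mathfrak B$:
$$\psi_h=\kappa(H^2)-2e_h(H)+\sum_{\Gamma':\,h\in N_{v'}}(H\cdot\beta_{v''})^2\,[\Gamma',1].\tag{4}$$
Indeed, let $C''$ be the divisor on the universal curve swept out by the piece $v''$. The class $H-[x_h]+\sum(H\cdot\beta_{v''})[C'']$ has degree zero on every component of every fibre, so it is pulled back from the base. Multiplying it by $H-[x_h]$ and pushing forward gives (4).

### 3.1. The strata

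The *leading term* of a WDVV relation based at $\Gamma$ is its decoration on $\Gamma$ itself. Let $A_\Gamma$ be $D_\Gamma$ modulo all leading terms.

Let $\beta_v\neq0$ and $h\in N_v$. Drop $v$ from the notation, and put $\psi_h=\kappa(H^2)-2e_h(H)\in A_\Gamma$. The following identities hold in $A_\Gamma$; compare [LP, MM].
$$\kappa(ab)=e_h(a)\kappa(b)+\kappa(a)e_h(b)+\psi_h\kappa(a)\kappa(b),\tag{5}$$
$$e_{h'}(a)=e_h(a)+\psi_h\kappa(a)\quad\text{for }h'\in N_v\setminus\{h\},\tag{6}$$
$$\psi_h=0\quad\text{if }|N_v|\ge3.\tag{7}$$
To prove them, start with the insertions $(h,H,a,b)$, which give
$$e_h(H)\kappa(a)\kappa(b)+\kappa(ab)=e_h(a)\kappa(b)+\kappa(a)\kappa(Hb).$$
Setting $b=H$ gives $\kappa(Ha)=e_h(a)+(\psi_h+e_h(H))\kappa(a)$. Substituting this back gives (5). The insertions $(h,h',H,a)$ give $\kappa(Ha)=e_h(H)\kappa(a)+e_{h'}(a)$, hence (6). The insertions $(h'',h,h',a)$ give $e_{h'}(a)=e_h(a)$, hence (7).

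**Lemma 3.** *We have*
$$A^*(\mathfrak B^\circ_\Gamma)=A_\Gamma,\qquad H^*(\mathfrak B^\circ_\Gamma)=A_\Gamma\otimes H^*\Big(\prod_{|N_v|\ge3}M_{0,N_v}\Big).$$

*Proof.* Write $\Lambda=\mathbb Q[a_1,\dots,a_r]$. Suppose first that $\Gamma$ has a flag $h_0$. Root the tree at $h_0$, and let $h(v)$ be the flag at $v$ pointing towards the root. By (5)–(7), $A_\Gamma$ is generated by:

- the classes $e_{h_0}(a_j)$;
- the classes $\kappa_v(a_j)$ with $\beta_v\neq0$ and $\deg a_j\ge2$;
- the classes $\psi_{h(v)}$ with $|N_v|\le2$.

Let $\mathfrak M_v$ be the stack of smooth $N_v$-pointed rational curves. For $|N_v|\geq3$ it is $M_{0,N_v}$, which is open in an affine space. Otherwise it is $B\mathbb G_m$ or $B(\mathbb G_a\rtimes\mathbb G_m)$, with Chow and cohomology ring $\mathbb Q[\psi_{h(v)}]$.

Recording the curve and the fibre of the bundle at $h(v)$ makes $\mathfrak B^\circ_{N_v,\beta_v}$ a fibre bundle over $\mathfrak M_v\times BP$. Its fibre is the stack $\Omega$ of Lemma 2, or a point if $\beta_v=0$. Adding vertices outwards from the root exhibits $\mathfrak B^\circ_\Gamma$ as a tower of such bundles over $BP\times\prod\mathfrak M_v$.

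By Lemmas 1 and 2 and formula (4), the listed classes generate its Chow ring. By Leray–Hirsch, its cohomology is the polynomial algebra on the listed classes over $H^*(\prod M_{0,N_v})$. This proves both claims.

It remains to treat one vertex without flags. Take $a_1=H$. The insertions $(a,b,H,H)$ give
$$\kappa(ab)=\kappa(Ha)\kappa(b)+\kappa(a)\kappa(Hb)-\kappa(H^2)\kappa(a)\kappa(b).\tag{8}$$
Let $R\subset A_\Gamma$ be generated by the $\kappa(a_j)$, the $\kappa(Ha_j)$ and $\kappa(H^3)$. The subspace
$$\Sigma=\{a:\ \kappa(a),\kappa(Ha)\in R\}$$
contains $1$, $H^2$ and all $a_j$. By (8), $\kappa(ab)\in R$ for $a,b\in\Sigma$. Taking $b=H^2$ shows that $H\Sigma\subset\Sigma$. It follows that $\Sigma$ is closed under products. Thus $\Sigma=\Lambda$ and $R=A_\Gamma$.

Here $\mathfrak B^\circ$ is a bundle over $BPGL_2$ with fibre $\mathrm{Bun}_P$. On the fibre, $\kappa(Ha_j)=e_\infty(a_j)+e_\infty(H)\kappa(a_j)$. So these classes and the nonconstant $\kappa(a_j)$ are free generators of the ring of the fibre.

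Write $H=\pi^*y-\frac12c_1(\omega_\pi)$ and $c_1(\omega_\pi)^2=\pi^*z$. Then $z$ generates $A^*(BPGL_2)=H^*(BPGL_2)$, and $z=4\kappa(H^3)-3\kappa(H^2)^2$. We conclude as before. ∎

### 3.2. Completeness of WDVV on $\mathfrak B$

**Theorem 4.** *The map $\mathcal W\to A^*(\mathfrak B)$ is an isomorphism.*

*Proof.* Let $F^p\subset\mathfrak B$ be the closed locus with at least $p$ nodes, and put $S^p=F^p\setminus F^{p+1}$. There are finitely many stable trees. Lemma 3 and excision therefore give surjectivity.

For a stack $Y$, let $\mathsf P(Y)=\bigoplus_kW_{-2k}H^{BM}_{2k}(Y)$ be the lowest weight part of its even Borel–Moore homology. We prove the following by descending induction on $p$.

> A combination $x$ of decorated trees with at least $p$ edges, whose class in $\mathsf P(F^p)$ is zero, is a combination of WDVV relations.

The case $p=0$ gives injectivity.

Write $x=\sum[\Gamma,c_\Gamma]+x'$. Here $\Gamma$ runs over the trees with $p$ edges, $c_\Gamma$ is $\operatorname{Aut}\Gamma$-invariant, and the trees in $x'$ have more edges. Restriction to $S^p$ and Lemma 3 show that each $c_\Gamma$ is a sum of leading terms. WDVV relations based at these trees vanish in $\mathsf P(F^p)$. After subtracting such relations, we may assume that all trees in $x$ have at least $p+1$ edges.

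The class of $x$ in $\mathsf P(F^{p+1})$ now maps to zero in $\mathsf P(F^p)$. Consider the long exact sequence of mixed Hodge structures for $F^{p+1}\subset F^p$, and apply Poincaré duality on $S^p$. It shows that this class is the boundary of an element of $\bigoplus_j\operatorname{gr}^W_{2j}H^{2j-1}(S^p)$.

The space $M_{0,n}$ is a hyperplane arrangement complement. So $H^i(M_{0,n})$ is pure of weight $2i$, and $H^1$ is spanned by logarithmic differentials of cross-ratios. By Lemma 3, our element is therefore a sum of classes
$$\xi_{\Gamma*}(c\cup d\log\rho),$$
where $c\in D_\Gamma$ and $\rho$ is the cross-ratio of four flags at a vertex.

Up to sign, the boundary of such a class is $\xi_{\Gamma*}(c\cap\operatorname{div}\rho)$. This is the class in $\mathsf P(F^{p+1})$ of a WDVV relation with four flag insertions. Such a relation has no leading term. After subtracting these relations, $x$ vanishes in $\mathsf P(F^{p+1})$, and the induction hypothesis applies. ∎

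### 3.3. Rules of calculation and proof of Theorem A

We identify $\mathcal W$ with $A^*(\mathfrak B)$. The boundary of $\mathfrak B$ has normal crossings, so the excess intersection formula [GrP, Appendix] gives
$$[\Gamma_1,c_1]\,[\Gamma_2,c_2]=\sum\xi_{\Gamma*}\Big(c_1c_2\prod(-\psi_h-\psi_{h'})\Big).$$
The sum is over isomorphism classes of trees $\Gamma$ with contractions onto $\Gamma_1$ and $\Gamma_2$, such that no edge is contracted by both. The product is over the edges $(h,h')$ contracted by neither.

The $\psi$ classes are removed one at a time using (4). At a vertex of degree zero, one uses instead that $\psi_h$ is the sum of the boundary divisors separating $h$ from two fixed other flags.

Forgetting a leg $h$ at a vertex $v$ acts as follows.

- If $\beta_v\ne0$, the factor $e_h(a)$ becomes $\kappa_v(a)$.
- If $\beta_v=0$ and $|N_v|=3$, the vertex is removed, and its evaluation class passes to the remaining edge or leg.
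- Otherwise the result is zero.

These rules and Grothendieck–Riemann–Roch compute the classes (2).

Let $\mathcal N=\ker(\mathcal W\to\mathcal W(X))$. It is spanned by the trees whose decoration has a factor $e_h(a)$ or $\kappa_v(a)$ with $a\in\Lambda_G^+\Lambda$. By the rules above, the spaces $\mathcal N$ are ideals, closed under gluing and under $\pi_*$. The image of $\mathcal N$ in $A_G^*(\overline M)$ is the ideal generated by $\Lambda_G^+$, because $a\in\Lambda_G$ is the image of $e_h(a)$ or of $\kappa(aH)$.

*Proof of Theorem A.* Since $\mathcal U$ is open, $\mathcal W$ surjects onto $A^*(\mathcal U)=A^*_G(\overline M)$. Since $A^*(\overline M)=A_G^*(\overline M)/(\Lambda_G^+)$, the ring $\mathcal W(X)$ surjects onto $A^*(\overline M)$.

Apply Lemma 1 to $\overline M\times\overline M\to\overline M$. It shows that the diagonal is a sum of exterior products of algebraic classes. The stack $\overline M$ is smooth and proper, so the diagonal acts as the identity on Chow groups and on cohomology. Hence every cohomology class is algebraic, and every homologically trivial cycle is zero.

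In particular there is no odd cohomology, so $H_G^*(\overline M)$ is free over $\Lambda_G$. Lifts of a basis of $A^*(\overline M)$ generate $A_G^*(\overline M)$ by graded Nakayama, and they map to a basis of $H^*_G(\overline M)$. So the equivariant cycle map is bijective too. Finally, $H^*(\overline M)=\mathcal W/(I+\mathcal N)$. ∎

We record one more formula. Over $\mathfrak B^\circ$, the universal curve is a $\mathbb P^1$-bundle. With $\sigma=[x_h]$ we have
$$\sigma(\sigma+\psi_h)=0,\qquad c_1(T_\pi)=2\sigma+\psi_h,\qquad a=e_h(a)+\kappa(a)(\sigma+\psi_h).$$
Since $K_h(\mathcal O)=0$, Riemann–Roch gives
$$\operatorname{ch}K_h(E)\big|_{\mathfrak B^\circ}=\kappa(\operatorname{ch}E)\,\frac{\psi_h}{1-e^{-\psi_h}}.\tag{9}$$

## 4. Reduction to smooth curves

Let $Z=\mathfrak B\setminus\mathcal U$, so that $I$ is the image of $A_*(Z)$. If $\beta=0$, then $Z$ is empty and $I=0$.

Both $\pi^*$ and $\pi_*$ preserve the ideals $I$. For $r\in\mathcal W_{\emptyset,\beta}$ we have $r=\pi_*(e_1(H)\pi^*r)$. Hence $I_{\emptyset,\beta}=\pi_*I_{\{1\},\beta}$.

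Gluing $r\in I_{N_v,\beta_v}$ into $[\Gamma,c]$ produces $\xi_{\Gamma*}(c\,p_v^*r)$. Put $\mathfrak B^\flat=\mathfrak B^\circ\cup\mathcal U$. This open substack contains $Z^\circ$ as a closed substack with complement $\mathcal U$.

**Lemma 5.** *We have $\mathcal W/I^\partial=A^*(\mathfrak B^\flat)$. Consequently $I/I^\partial$ is the image of $A_*(Z^\circ)$.*

*Proof.* We must show that $I^\partial$ is the image of $A_*(Z\cap F^1)$.

A $G$-bundle on a tree of rational curves is trivial exactly when it is trivial on each component. Thus
$$\xi_\Gamma^{-1}Z=\bigcup_vp_v^{-1}Z_v,$$
where $Z_v\subset\mathfrak B_{N_v,\beta_v}$ is the corresponding locus. So glued relations come from cycles on $Z\cap F^1$.

Conversely, root $\Gamma$ at $v$. As in Lemma 3, the map $\mathfrak B^\circ_\Gamma\to\mathfrak B^\circ_{N_v,\beta_v}$ is a tower of bundles with fibres $\Omega$ and $\mathfrak M_w$. By Lemma 1, the Chow group of the preimage of $Z^\circ_v$ is spanned by $D_\Gamma\cap p_v^*A_*(Z_v^\circ)$.

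Every cycle on $Z_v^\circ$ extends to $Z_v$. Excision along the filtration $Z\cap F^p$ now shows that $A_*(Z\cap F^1)$ is spanned by the classes $\xi_{\Gamma*}(c\cap p_v^*z)$ with $z\in A_*(Z_v)$. Their images lie in $I^\partial$. ∎

## 5. Proof of Theorem B

**Proposition 6.** *Let $\beta\ne0$ and $h\in N$. Let $0=V_0\subset\dots\subset V_\ell=V$ be $P$-modules such that:*

- *$V^\vee$ is a quotient of a $G$-module;*
- *$P$ acts transitively on each $V_j\setminus V_{j-1}$;*
- *$H^0(C,V(-1))\ne0$ at every point of $Z^\circ$.*

*Then $I/I^\partial$ is generated by the Chern relations for the $V_j^\vee$.*

*Proof.* **Step 1: a cover of $Z^\circ$.** Put
$$Y_j=\operatorname{Proj}\operatorname{Sym}R^1\pi_*(V_j^\vee(-x_h)),\qquad\zeta=c_1(\mathcal O_{Y_j}(1)).$$
By relative duality, $Y_j$ parametrizes lines in $H^0(C,V_j\otimes\omega_C(x_h))$. On a smooth curve, $\omega_C(x_h)\cong\mathcal O(-1)$.

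There are closed embeddings $Y_{j-1}\subset Y_j$. The stack $Y_\ell$ is empty over $\mathcal U$, and $Y_\ell^\circ\to Z^\circ$ is projective and surjective. So $A_*(Y_\ell^\circ)$ surjects onto $A_*(Z^\circ)$.

Represent $K_h(V_j^\vee)$ by a complex of vector bundles $K^0\to K^1$, and let $d_j$ be its rank. In the projective bundle of lines in $K^{1\vee}$, the stack $Y_j$ is the zero locus of a section of $K^{0\vee}(1)$. Let $[Y_j]^{\rm vir}$ be the localized Euler class. By the definition of Segre classes, $\zeta^i\cap[Y_j]^{\rm vir}$ pushes forward to
$$c_{d_j+1+i}(K^{0\vee}-K^{1\vee})=\pm\,c_{d_j+1+i}\big(K_h(V_j^\vee)\big).$$

By Lemma 5 and excision, it therefore suffices to prove two facts about $Y=Y_j^\circ\setminus Y_{j-1}^\circ$.

(a) $Y$ is smooth of the expected dimension, so $[Y_j]^{\rm vir}$ restricts to $[Y]$.

(b) $A^*(Y)$ is generated by $\zeta$ over $A^*(\mathfrak B^\circ)$.

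**Step 2: smoothness.** Deformations of a $P$-bundle $\mathcal P$ with a section $s$ of $V_j(-1)$ are governed by the complex
$$\mathfrak p_{\mathcal P}\longrightarrow V_j(-1),\qquad u\mapsto u\cdot s,$$
in degrees $0$ and $1$. On $Y$, the section $s$ lies generically outside $V_{j-1}$. By transitivity the cokernel is a torsion sheaf. The obstruction space $\mathbb H^2$ is $H^1$ of this cokernel, so it vanishes.

Thus $Y$ is smooth over the stack of curves, and it has the expected dimension by Riemann–Roch. This proves (a). By Lemma 1, we may fix the pointed curve $C=\mathbb P^1$ when proving (b).

**Step 3: retraction to the Levi subgroup.** The module $U=V_j/V_{j-1}$ is irreducible, so it is an $L$-module. The group $L$ is transitive on $U\setminus0$. Let $\mathcal Y^{(k)}$ classify $L$-bundles of degree $\beta$ with a line in $H^0(U(-1-k))$. As in Step 2, it is smooth of the expected dimension.

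Split $V_j=V_{j-1}\oplus U$ as an $L$-module. Take $\lambda$ and $\phi_t$ as in Lemma 2, and let $w$ be the weight of $\lambda$ on $U$. For $0\neq y\in U$, transitivity gives $\mathfrak u\cdot y=V_{j-1}$, where $\mathfrak u$ is the nilradical of $\mathfrak p$. So all weights of $\lambda$ on $V_{j-1}$ exceed $w$.

The maps $t^{-w}\lambda(t)$ on $V_j$ therefore extend to $t=0$, where they give the projection onto $U$. They are equivariant with respect to $\phi_t$. Together these maps define an $\mathbb A^1$-homotopy from the identity of $Y$ to the composite $Y\to\mathcal Y^{(0)}\to Y$. Hence $A^*(\mathcal Y^{(0)})\to A^*(Y)$ is surjective.

**Step 4: stratification by zeros.** It remains to show that $A^*(\mathcal Y^{(0)})$ is generated by $\zeta$ over $A^*(\mathrm{Bun}_L)$. Stratify $\mathcal Y^{(0)}$ by the degree $k$ of the zero divisor of the section.

Let $\mathbb P^k$ be the space of effective divisors $D$ of degree $k$, with hyperplane class $\eta$. The condition $s|_D=0$ cuts out
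$$\mathbb P^k\times\mathcal Y^{(k)}\subset\mathbb P^k\times\mathcal Y^{(0)}.$$
This is the zero locus of a section of $\mathcal E\otimes\mathcal O(1)$, where $\mathcal E$ has rank $k\dim U$ and is pulled back from $\mathbb P^k\times\mathrm{Bun}_L$. The section is regular by the dimension count.

The open part where the residual section vanishes nowhere maps bijectively to the $k$-th stratum. This open part is $\mathbb P^k\times\mathrm{Bun}_Q$, where $Q\subset L$ is the stabilizer of a line in $U$.

Since $L/Q=\mathbb P(U)$, the ring $A^*(BQ)$ is generated over $A^*(BL)$ by the first Chern class of that line. On the stratum, the Künneth components of this class are a constant and $\eta-\zeta$. By Lemma 2, the Chow ring of $\mathbb P^k\times\mathrm{Bun}_Q$ is generated by $\eta$ and $\zeta$ over $A^*(\mathrm{Bun}_L)$.

By excision, $A^*(\mathcal Y^{(0)})$ is therefore spanned by the pushforwards from $\mathbb P^k\times\mathcal Y^{(0)}$ of the classes
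$$c\,\eta^i\zeta^{i'}c_{\rm top}(\mathcal E\otimes\mathcal O(1)),\qquad c\in A^*(\mathrm{Bun}_L).$$
Each pushforward is a polynomial in $\zeta$ over $A^*(\mathrm{Bun}_L)$. This proves (b). ∎

*Proof of Theorem B.* Let $V$ be the standard representation. Its $P$-submodules form a chain. In the symplectic case the chain consists of an isotropic flag and the orthogonal complements of its members. The nonzero $P$-orbits in $V$ are the sets $V_j\setminus V_{j-1}$. This is clear for $SL(V)$, and it follows from Witt's theorem for $Sp(V)$.

A $G$-bundle on $\mathbb P^1$ is nontrivial exactly when the associated degree zero bundle $V$ has a positive summand. So Proposition 6 applies and gives $I=I^\partial+J$. By induction on $\beta$, and then on $|N|$, we have $I^\partial\subset J$. ∎

## 6. Proof of Theorem C

Let $F=\mathbb Q(\mathfrak t)$, and make $\mathcal W/J$ a $\Lambda_G$-module through a chosen leg. It surjects onto the free module $H^*_G(\overline M)$. Neither $\overline M$ nor its $T$-fixed locus has odd cohomology, and their coarse spaces have the same Euler characteristic. So the rank of this free module is $\dim H^*(\overline M^T)$. It suffices to prove
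$$\dim_F\,(\mathcal W/J)\otimes_{\Lambda_G}F\le\dim H^*(\overline M^T).\tag{10}$$

Filter $\mathcal W/J$ by the number of edges. Let $\bar A_\Gamma$ be $A_\Gamma$ modulo the restrictions of the Chern relations at all vertices. These restrictions are given by (9). The associated graded module is a quotient of $\bigoplus_\Gamma(\bar A_\Gamma)_{\operatorname{Aut}\Gamma}$.

**Step 1: $\bar A_\Gamma\otimes F$ is a product of copies of $F$.** If $E$ is a $G$-module, then $K_h(E)$ has rank zero. So (2) and (9) give $\kappa_v(\operatorname{ch}E)=0$ in $\bar A_\Gamma$. The homogeneous parts of these Chern characters span $\Lambda_G$. By (5) and (6), all $e_h$ agree on $\Lambda_G$, and all $\kappa_v$ are $\Lambda_G$-linear.

At each vertex with $\beta_v\ne0$, choose a flag $h$. Write $\psi=\psi_h$ and $e'=e_h+\psi\kappa_v$. By (5), $e'$ is a $\Lambda_G$-algebra homomorphism.

The algebra $\Lambda\otimes_{\Lambda_G}F$ consists of the $F$-valued functions on the finite set $X^T$. Hence $\bar A_\Gamma\otimes F$ splits into factors on which every $e_h$ and every $e'$ is evaluation at a fixed point.

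Consider a nonzero factor. Let $p$ and $p'$ be the points given by $e_h$ and $e'$ at $v$. Then
$$\kappa_v(ab)=a(p)\kappa_v(b)+\kappa_v(a)b(p'),\qquad\psi\,\kappa_v(a)=a(p')-a(p).\tag{11}$$
If $p=p'$, then $\kappa_v$ is a derivation of an algebra spanned by idempotents. It would vanish, contradicting $\kappa_v(H)=1$.

So $p\neq p'$. By (11), $\psi=H(p')-H(p)$ is a nonzero rational linear form on $\mathfrak t$, and every $\kappa_v(a)$ is a scalar. The factor is therefore $F$. By (7), $v$ has at most two flags. By (6), a second flag is labelled by $p'$.

**Step 2: the Chern relations force an invariant curve.** Let $E$ be a quotient of a $G$-module. Let $\mu_i$ and $\mu_i'$ be the weights of the associated bundle at $p$ and $p'$.

In our factor, the Chern polynomial of $K_h(E)$ has degree at most $d=c_1(E)\cdot\beta_v$. Write it as $\prod_{j=1}^d(1+tz_j)$ with $z_j\in\bar F$. By (9) and (11),
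$$\sum_ie^{t\mu_i'}-\sum_ie^{t\mu_i}=(1-e^{-t\psi})\sum_{j=1}^de^{tz_j}.$$
Distinct exponentials are linearly independent. So the multisets $\{\mu_i\}$ and $\{\mu_i'\}$ agree modulo $\mathbb Z\psi$.

Let $T'\subset T$ be the common kernel of the characters lying in $\mathbb Z\psi$. It has codimension one. The characters of $E_p$ and $E_{p'}$ agree on $T'$. Every irreducible $L$-module becomes a quotient of a $G$-module after a sufficiently ample twist. So the same agreement holds for all $L$-modules.

Characters of $L$ separate the $W_L$-orbits in $T$. Hence each element of $T'$ is fixed by some $w\in W$ with $wp=p'$. Since $W$ is finite, each component of $T'$ is fixed pointwise by one such $w$.

This $w$ is not the identity, and it fixes the hyperplane $\psi=0$. It is therefore the reflection $s_\gamma$ in a root $\gamma$ proportional to $\psi$. Thus $p'=s_\gamma p$, and the two points are joined by a $T$-invariant curve $C_\gamma$. Moreover
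$$T'\subset T^{s_\gamma}=\ker\gamma,$$
where the equality holds because coroots are injective in a simply connected group. Consequently $\gamma=k\psi$ for an integer $k$.

Choose the sign of $\gamma$ so that it is the cotangent weight of $C_\gamma$ at $p$. For $a$ of degree one, localization on $C_\gamma$ and (11) give
$$(a\cdot C_\gamma)\,\gamma=a(p')-a(p)=(a\cdot\beta_v)\,\psi .$$
So $\beta_v=k[C_\gamma]$, and $k>0$.

**Step 3: counting.** A $T$-fixed stable map consists of contracted curves at fixed points and covers of invariant curves totally ramified at the two fixed points. The coarse fixed locus is a disjoint union of finite quotients of products of spaces $\overline M_{0,n}$ [Ko, KP].

By Steps 1 and 2, each factor of $\bar A_\Gamma\otimes F$ is determined by a labelling of $\Gamma$ that comes from a fixed stable map. The isomorphism classes of such labelled trees index the strata of $\overline M^T$. So the associated graded space of $(\mathcal W/J)\otimes F$ is spanned by one symbol for each stratum.

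The WDVV relations at vertices of degree zero are homogeneous in the number of edges, so they hold among these symbols. By [KM], $H^*(\overline M_{0,n})$ is the span of the strata modulo exactly these relations. Taking products and finite quotients gives (10). ∎

## 7. Proof of Theorem D

**The pullback.** Suppose that $\bar\beta\neq0$. There is a morphism
$$q:(\mathfrak B^B_{N,\beta})^\flat\to\mathfrak B^P_{N,\bar\beta}.$$
On smooth curves it extends the structure group. On $\mathcal U$ it composes with $G/B\to G/P$ and stabilizes. The two definitions agree on the overlap, and $q^*$ preserves the classes $e_h(a)$ and $\kappa(a)$.

Above each node of the stabilized curve lies a chain of nodes. The smoothing parameter of the node is, up to a unit, the product of the parameters along the chain. Hence the pullback of $\xi_\Gamma$ is the sum, with multiplicity one, over choices of one node in each chain. These choices correspond to the gluing maps of the lifts $\tilde\Gamma$. By Lemma 5, $q^*$ is therefore the map (3). In particular, (3) is well defined.

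**Part 2.** A suitable lift exists: add a large multiple of the sum of the positive coroots of $L$ to any effective lift.

For such a lift, the bundle $\mathfrak p/\mathfrak b$ on a smooth curve is filtered by line bundles of degree at least $-1$. Its $H^1$ vanishes, so $q$ is smooth on the locus of smooth curves.

The stable map spaces are nonempty and irreducible, and maps with smooth domain are dense in them [FP, KP]. So the proper map
$$\overline M_{0,N}(G/B,\beta)\to\overline M_{0,N}(G/P,\bar\beta)$$
is surjective. A suitable power of an ample class, lifted to equivariant cohomology, pushes forward to a nonzero constant. By the projection formula, $q^*$ is injective on equivariant cohomology. This is Part 2.

**Part 1.** Write $\beta=\sum d_\delta\delta^\vee$ in terms of the simple coroots, with $d_\delta\geq0$. The invariant form is positive definite, so some simple root $\alpha$ has $m=\alpha\cdot\beta>0$. Since $m\le2d_\alpha$, the class $\beta'$ is effective. It is zero exactly when $\beta$ is a multiple of $\alpha^\vee$.

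Suppose that $\beta'=0$. On a smooth curve, the induced $P_\alpha$-bundle has degree zero. Its Levi quotient has splitting type $k\alpha^\vee$ for some $k$, and then $E_\alpha\cong\mathcal O(k)\oplus\mathcal O(-k)$. If $k=0$, the $P_\alpha$-bundle is trivial because $H^1(\mathcal O)=0$. So $k\neq0$ on $Z^\circ$. Proposition 6 now applies to $V=E_\alpha^\vee$ with its $B$-stable line, and it gives the claim.

Suppose that $\beta'\ne0$, and take $P=P_\alpha$. Then $\bar\beta\neq0$. Since $m>0$, the map $q$ in degree $\beta$ is smooth on the locus of smooth curves.

Its fibre there is the space of line subbundles of degree $-d_\alpha$ in $E_\alpha^\vee$. This is open in $\mathbb P H^0(E_\alpha^\vee(d_\alpha))$. Its Chow ring is generated by the hyperplane class, which is the restriction of $e_h(\omega_\alpha)$.

Extending the structure group does not change the $G$-bundle, so $q^{-1}(Z^P)=(Z^B)^\circ$. By Lemma 1, $A_*((Z^B)^\circ)$ is spanned by the classes
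$$e_h(\omega_\alpha)^i\cap q^*z,\qquad z\in A_*(Z^P).$$
By Lemma 5, the ideal $I^B_{N,\beta}/I^\partial$ is generated by $q_\beta^*I^P_{N,\bar\beta}$.

Finally, $\beta'$ is another lift of $\bar\beta$, and $\alpha\cdot\beta'\in\{0,-1\}$. Part 2 applied to $\beta'$ identifies $I^P_{N,\bar\beta}$ with the set of elements $r$ in the statement. ∎

## 8. Proof of Corollary E

Let $X=\mathbb P^r$. By Theorem B, it suffices to show that the Chern relations for $\mathcal O(1)$ and $V^\vee$ lie in $\mathcal N$.

On a genus zero curve, a line bundle of nonnegative degree on each component is globally generated. So $K_h(\mathcal O(1))$ is a vector bundle on all of $\mathfrak B$, and its Chern relations are already zero in $\mathcal W$.

For $V^\vee$, the homogeneous parts of $\operatorname{ch}V^\vee-\dim V$ lie in $\Lambda_G^+$. Since $K_h(\mathcal O)=0$, Riemann–Roch shows that every homogeneous part of $\operatorname{ch}K_h(V^\vee)$ lies in $\mathcal N$. So do its Chern classes of positive degree. Hence $I\subset\mathcal N$. The case $N=\emptyset$ follows by applying $\pi_*$.

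Now let $X=Gr(2,m)$ and $|N|=3$. Let $E$ be the dual tautological bundle, with Chern classes $c_1,c_2$. Then $H^*(X)$ is $\mathbb Q[c_1,c_2]$ modulo relations in degrees $m-1$ and $m$.

Put $R=\mathbb Q[x]/(x^{d+2})$. Define a homomorphism $e:H^*(X)\to R$ and a derivation $\kappa$ along $e$ by
$$e(c_1)=x,\qquad e(c_2)=0,\qquad\kappa(c_1)=d,\qquad\kappa(c_2)=(d+1)x .$$
Both are well defined, because $m-2\ge d+2$.

By Lemma 3 and (5)–(7), they define a ring homomorphism $\mathcal W\to A^*(\mathfrak B^\circ)\to R$ that kills $\mathcal N$. In terms of Chern roots, $e$ sends the roots to $x$ and $0$, and $\kappa$ sends them to $-1$ and $d+1$. By (9) with $\psi_h=0$,
$$\operatorname{ch}K_h(E)\mapsto d+1-e^x,\qquad c(K_h(E))\mapsto(1+x)^{-1}.$$
So $c_{d+1}(K_h(E))$ is nonzero in $\mathcal W(X)$. By (2), it vanishes in $H^*(\overline M)$. ∎
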